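\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mpro}[mthm]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hs}{\mathfrak{h}}
\newcommand{\Sc}{\mathcal{S}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ends}{Ends}
\DeclareMathOperator{\SL}{SL}

\title{Tame Boundaries of Higher Rank Lattices are Almost Flag Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study actions of irreducible higher rank lattices by homeomorphisms of compact spaces.
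We prove that a measurable boundary map into a tame action agrees almost everywhere with a generically continuous map, and that every tame boundary of the lattice is an almost one-to-one extension of a flag manifold.
Compact median algebras without infinite cubes are tame, and in these the lattice always preserves a finite cube.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the regularity of boundary maps.
Such maps exist for soft reasons, but they are only measurable, and rigidity theorems come from showing that they are better than that.
Bader and Taller \cite{BT2} studied the existence and uniqueness of boundary maps into compact median algebras with countable intervals, for an arbitrary countable group.
Here the group is a higher rank lattice, and we determine the maps.
We do so for all \emph{tame} targets, a class which contains these median algebras as well as projective spaces and the circle.
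The principal result is Theorem~\ref{thm:boundary}: every tame boundary of such a lattice is a flag manifold, up to an almost one-to-one extension.

Let $\Gamma$ be a countable group.
A \emph{$\Gamma$-space} is a non-empty compact metrizable space on which $\Gamma$ acts by homeomorphisms.
It is \emph{tame} if every sequence in $\Gamma$ has a subsequence which converges pointwise on it.
This notion goes back to K\"ohler \cite{Koh}; see also \cite{GM,Gla}.
Examples include projective actions over local fields, actions on the circle, convergence actions, and subshifts of finite Vapnik--Chervonenkis dimension.

We begin by adding median algebras to this list.
As in \cite{BT2}, they are taken to be \emph{sclocc}, see \S\ref{sec:prelim}.
We say that $M$ \emph{has no infinite cube} if no subalgebra of $M$ is isomorphic to $\{0,1\}^{\N}$.
This holds when the intervals of $M$ are countable, and also when $M$ has finite rank.
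In the latter case the next statement is due to Megrelishvili \cite{Meg}.

\begin{mpro}\label{prop:tame}
Let $M$ be a sclocc median algebra with no infinite cube.
Then every action of a countable group on $M$ by continuous automorphisms is tame.
\end{mpro}

From now on, $G$ is a connected semisimple Lie group with finite center, without compact factors and of real rank at least two, $\Gamma<G$ is an irreducible lattice, and $P<G$ is a minimal parabolic subgroup.
Manifolds carry their Lebesgue measure class, and measurable maps are considered up to null sets.

A $\Gamma$-space $X$ is a \emph{boundary}, in the sense of Furstenberg, if it is minimal and every orbit closure in $\Prob(X)$ contains a Dirac mass.
A continuous surjection is \emph{almost one-to-one} if every non-empty open subset of its domain contains the preimage of a non-empty open set.
Such a map restricts to a homeomorphism between dense $G_\delta$ sets.
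The flag manifolds $G/Q$, for $P\leq Q\leq G$, are tame boundaries of $\Gamma$.

\begin{mthm}\label{thm:boundary}
Let $X$ be a tame boundary of $\Gamma$.
Then there exist a parabolic subgroup $Q\geq P$ and a continuous almost one-to-one $\Gamma$-map $\pi:X\to G/Q$.
Moreover, there is a unique measurable $\Gamma$-map $G/P\to\Prob(X)$.
Its values are Dirac masses, and it is the composition of $G/P\to G/Q$ with a measurable section of $\pi$.
\end{mthm}

No smooth, metric or algebraic structure is assumed on $X$.
We deduce Theorem~\ref{thm:boundary} from a statement which does not even assume minimality.
The \emph{essential image} of a measurable map is the support of the image measure.

\begin{mthm}\label{thm:map}
Let $X$ be a tame $\Gamma$-space, let $\varphi:G/P\to X$ be a measurable $\Gamma$-map, and let $X_\varphi$ be its essential image.
Then $X_\varphi$ is minimal, and there exist a parabolic subgroup $Q\geq P$ and a continuous almost one-to-one $\Gamma$-map $\pi:X_\varphi\to G/Q$ such that $\varphi$ is the composition of $G/P\to G/Q$ with a measurable section of $\pi$.
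In particular, $\varphi$ agrees a.e.\ with a map which is continuous at every point of a dense $G_\delta$ set.
\end{mthm}

Since the action on $G/P$ is amenable, the theorem applies to every tame compact convex set.
Thus, for any tame $\Gamma$-space $X$, either $X$ has an invariant probability measure, or $\Prob(X)$ contains an almost one-to-one extension of some $G/Q$ with $Q\neq G$.
Likewise, let $\Gamma$ act by linear isometries on a separable Banach space which does not contain $\ell^1$.
By Rosenthal's theorem, every non-empty invariant weak$^*$ compact convex subset of the dual is tame, so it contains a fixed point or such an extension.

For projective targets, the regularity of $\varphi$ is the central step in Margulis' superrigidity theorem \cite[Ch.~VII]{Mar}, and our proof starts as his does.
His argument continues with algebraic geometry, which is not available here.
When $X$ is a continuous image of $G/P$, Theorem~\ref{thm:boundary} is Dani's factor theorem \cite{Dan}.
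For the circle, a complete description is due to Ghys \cite{Ghy}, see also \cite{BM}.
Margulis' factor theorem identifies the measure space $(X,\varphi_*\mathrm{Leb})$ with a flag manifold, and \cite{BRW} provides measurable projective factors for smooth actions, but neither of these sees the topology of $X$.
Finally, Glasner \cite{Gla} describes the minimal tame actions of an arbitrary group in terms of a tame boundary, which is left undetermined.
Theorem~\ref{thm:boundary} determines it for $\Gamma$.
We do not classify the minimal tame actions which are not boundaries.

For the targets of Proposition~\ref{prop:tame}, only the trivial flag manifold occurs.

\begin{mthm}\label{thm:median}
Let $\Gamma$ act by continuous automorphisms on a non-empty sclocc median algebra $M$ with no infinite cube.
Then every measurable $\Gamma$-map $G/P\to M$ is constant, and $\Gamma$ preserves a finite cube in $M$.
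\end{mthm}

In particular, the only minimal $\Gamma$-median algebras in the class of \cite{BT2} are finite cubes.
Finite orbits were known for dendrites \cite{DM}, and for isometric actions on finite dimensional CAT(0) cube complexes \cite{CFI} and on median spaces of finite rank \cite{Fio2}.
See \cite{CM} for isometric actions in infinite rank.

The following examples show what cannot be improved.

\begin{example}
The map $\pi$ need not be injective.
Take $G=\SL_3(\R)$ and a $\Gamma$-orbit $\Sigma\subset\mathbb{P}^2(\R)$.
Send $x\notin\Sigma$ to the tuple formed by $x$ and the lines joining it to the points of $\Sigma$, and let $X$ be the closure of the image.
This is $\mathbb{P}^2(\R)$ with each point of $\Sigma$ blown up to a circle, and it is a boundary.
It is tame by the argument for projective spaces in \S\ref{sec:prelim}, applied to the linear maps $x\mapsto z\wedge\gamma x$ for $z\in\Sigma$.
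\end{example}

\begin{example}
Theorem~\ref{thm:boundary} fails in rank one.
A surface group in $\mathrm{PSL}_2(\R)$ surjects onto the free group $F_2$, so $\partial F_2$ is a tame boundary of it.
This action is not faithful, hence it does not map onto the circle.
\end{example}

\begin{example}
Theorem~\ref{thm:median} fails if infinite cubes are allowed.
Let $\Gamma=\SL_2(\Z[\sqrt2])$ act on $\mathbb{P}^1(\R)$, and let $\mathcal{W}$ consist of the translates of a half-open arc and of its complement.
Let $M\subset\{0,1\}^{\mathcal{W}}$ be the set of pairwise intersecting families which contain one arc from each complementary pair.
This is a sclocc median algebra.
An invariant probability measure would choose some arc with probability at least $1/2$.
That is impossible, since every arc has three disjoint translates.
\end{example}

\section{Tame Actions And Median Algebras}\label{sec:prelim}

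This section collects the definitions and the known results that we use.

Finite products and closed invariant subsets of tame $\Gamma$-spaces are tame.
If $X$ is tame then so is $\Prob(X)$, by dominated convergence.
Projective actions are tame as well.
Indeed, after rescaling, a subsequence of any sequence of non-zero linear maps converges to a non-zero map.
This gives pointwise convergence off its kernel, and one repeats the argument on the kernel.

Tameness will enter through the following theorem.

\begin{theorem}[{van Handel, \cite[Theorem 1.3]{vH}}]\label{thm:brackets}
Let $\mathcal{F}$ be a countable family of Borel functions from a standard Borel space to $[0,1]$, which is totally bounded in $L^1(\lambda)$ for every probability measure $\lambda$.
Then for every such $\lambda$ and every $\epsilon>0$ there are finitely many pairs of Borel functions $0\leq l_j\leq u_j\leq 1$ with $\int(u_j-l_j)\,d\lambda<\epsilon$, such that each $f\in\mathcal{F}$ satisfies $l_j\leq f\leq u_j$ for some $j$.
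\end{theorem}

If $X$ is tame and $f:X\to[0,1]$ is continuous, then $\{f\circ\gamma:\gamma\in\Gamma\}$ satisfies the hypothesis, again by dominated convergence.

\begin{lemma}\label{lem:almost}
Let $\pi:Z\to Y$ be an almost one-to-one map of compact metric spaces.
\begin{enumerate}
\item For every $\epsilon>0$, the points whose fiber has diameter less than $\epsilon$ form a dense open subset of $Y$. The one-point fibers lie over a dense $G_\delta$ set, and their union is dense in $Z$.
\item If $\pi$ is a map of $\Gamma$-spaces and $Y$ is minimal, then $Z$ is minimal.
\end{enumerate}
\end{lemma}
\begin{proof}
The set in (1) is open because $\pi$ is closed.
It is dense because the preimage of a non-empty open set contains an open set of small diameter, and the latter contains a fiber.
The rest of (1) follows from Baire's theorem and the definition.
In (2), a non-empty closed invariant set meets every fiber, hence every non-empty open set.
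\end{proof}

We turn to median algebras, following \cite{Rol,Fio1,BT2}.
These may be defined as the subsets of cubes $\{0,1\}^I$ which are closed under the coordinatewise majority operation $m$.
The \emph{interval} $[x,y]$ consists of the points $z$ with $m(x,y,z)=z$, and a set is \emph{convex} if it contains the interval between any two of its points.
A \emph{half-space} is a convex set $\hs$ whose complement $\hs^*$ is convex, and $\{\hs,\hs^*\}$ is then a \emph{wall}.
Walls separate points.
A wall \emph{cuts} a set if both of its sides meet that set.
The algebra is \emph{sclocc} if it carries a compact metrizable topology for which $m$ is continuous and which has a basis of open convex sets.
We write $\Ends(M)$ for the set of $x\in M$ such that $[x,x^*]=M$ for some $x^*$.

\begin{lemma}[{\cite{Rol,Fio1,BT1}, see \cite[\S2 and \S4.1]{BT2}}]\label{lem:median}
Let $M$ be a sclocc median algebra.
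\begin{enumerate}
\item Pairwise intersecting closed convex sets have a common point.
\item For every non-empty closed convex set $C$ there is a map $\pi_C:M\to C$, the gate-projection, with $\pi_C(x)\in[x,z]$ for all $x\in M$ and $z\in C$.
\item Intervals are closed and convex, and so is the convex hull of finitely many closed convex sets.
\item If $C$ and $C'$ are disjoint closed convex sets, then some open half-space contains $C$ and misses $C'$.
\item If $\Ends(M)$ is non-empty, then it is a subalgebra isomorphic to a cube.
\end{enumerate}
\end{lemma}

The closure of a convex set is convex, so every point has a basis of closed convex neighborhoods.
Together with (3) and (4), this gives the following.

\begin{lemma}\label{lem:nbhd}
Every open convex subset of $M$ is the increasing union of a sequence of closed convex sets whose interiors cover it.
Two disjoint closed convex sets have disjoint closed convex neighborhoods.
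\end{lemma}

\section{Infinite Cubes And Proof Of Proposition \ref{prop:tame}}

Fix a sclocc median algebra $M$.

\begin{lemma}\label{lem:cube}
For $i\in\N$ let $A_i,B_i\subset M$ be disjoint closed convex sets.
Suppose that for $i\neq j$, each of $A_i,B_i$ meets each of $A_j,B_j$.
Then $M$ has an infinite cube.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:median}(2), a gate-projection $\pi_C$ maps every convex set which meets $C$ into itself.
Hence it preserves both sides of a wall which cuts $C$, while for any other wall it moves all points to the side containing $C$.

Put $r_i^0=\pi_{A_i}\pi_{B_i}$ and $r_i^1=\pi_{B_i}\pi_{A_i}$.
Fix $x\in M$, and define $x_n:\{0,1\}^\N\to M$ by
\[ x_n(\sigma)=r_n^{\sigma_n}\cdots r_1^{\sigma_1}(x). \]
For $i\leq n$, the point $x_n(\sigma)$ lies in $A_i$ if $\sigma_i=0$ and in $B_i$ if $\sigma_i=1$.

Consider a wall.
If it separates $A_i$ from $B_i$ for some $i\leq n$, then the side of $x_n(\sigma)$ is determined by $\sigma_i$.
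Otherwise, for each $i\leq n$ the maps $r_i^0$ and $r_i^1$ have the same effect on the two sides, and the side of $x_n(\sigma)$ does not depend on $\sigma$.
As walls separate points, $x_n$ is a median morphism.
The pointwise limit of the maps $x_n$ along a free ultrafilter is again a median morphism.
It is injective, since $A_i$ and $B_i$ are closed and disjoint.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tame}]
Let $(\gamma_n)$ be a sequence in the group, and let $A,B$ be disjoint closed convex sets.
Put $A_n=\gamma_n^{-1}A$ and $B_n=\gamma_n^{-1}B$.
By Ramsey's theorem and Lemma~\ref{lem:cube}, we can pass to a subsequence along which a fixed one of
\[ A_i\cap A_j,\quad A_i\cap B_j,\quad B_i\cap A_j,\quad B_i\cap B_j \]
is empty for all $i<j$.
Then no point belongs both to infinitely many $A_n$ and to infinitely many $B_n$.
There are countably many pairs $(A,B)$ such that any two distinct points lie in the two interiors of one of them.
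Along a diagonal subsequence, no sequence $(\gamma_nx)$ has two accumulation points.
\end{proof}

\section{Technical Lemmata On Measurable Maps}

In this section $X$ is a tame $\Gamma$-space.
We write $|E|$ for Lebesgue measure.

\subsection{Homogeneous families}
Let $L$ be the line or the circle.
For any $\Gamma$-space $Y$, let $\Map(L,Y)$ be the Polish space of measurable maps $L\to Y$, with the topology of local convergence in measure.
The group $\Gamma$ acts on it by post-composition and $L$ acts by translations, both by homeomorphisms.

\begin{definition}
A subset $\Sc\subset\Map(L,Y)$ is \emph{homogeneous} if it is invariant under translations and is contained in the closure of a single $\Gamma$-orbit.
\end{definition}

The next lemma is a uniform version of Talagrand's observation \cite{Tal} that a function whose translates form a small family is Riemann integrable.
The same phenomenon is behind the regularity of tame almost automorphic systems in \cite{CS,FGJO}.

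\begin{lemma}\label{lem:interval}
Let $\Sc\subset\Map(\R,X)$ be homogeneous, and let $f:X\to[0,1]$ be continuous.
Let $I$ be a bounded open interval and $E\subset I$ a non-null set.
There exists $\delta>0$ such that, if $\xi\in\Sc$ and $f\circ\xi=1$ a.e.\ on $E$, then $f\circ\xi>0$ a.e.\ on some subinterval of $I$ of length $\delta$.
\end{lemma}
\begin{proof}
Let $\Sc\subset\overline{\Gamma\xi_0}$ and put $J=I-[0,1]$.
Apply Theorem~\ref{thm:brackets} to the image under $\xi_0$ of the normalized Lebesgue measure of $J$, and pull back by $\xi_0$.
We obtain functions $0\leq l_j\leq u_j\leq1$ on $J$, for $1\leq j\leq N$, with
\[ \int_J(u_j-l_j)<|E|/2, \]
such that each $f\circ\gamma\xi_0$ lies a.e.\ on $J$ between $l_j$ and $u_j$ for some $j$.
This condition is closed in $L^1(J)$, so it holds for $f\circ\xi$ whenever $\xi\in\Sc$.
Extend $l_j$ by zero, and choose $0<\delta<|I|/2$ such that
\[ \|l_j(\cdot+s)-l_j\|_{L^1(\R)}<\frac1{2N}\qquad\text{for all } j \text{ and all } |s|\leq\delta. \]

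Let $\xi\in\Sc$ and $h=f\circ\xi$.
Since $\Sc$ is translation invariant, $[0,1]$ is covered by the closed sets
\[ S_j=\{s\in[0,1]\ :\ l_j\leq h(s+\cdot)\leq u_j\ \text{a.e.\ on } J\}. \]
Fix $j$ with $|S_j|\geq1/N$, and for $t\in I$ define
\[ h^-(t)=\frac1{|S_j|}\int_{S_j}l_j(t-s)\,ds,\qquad h^+(t)=\frac1{|S_j|}\int_{S_j}u_j(t-s)\,ds. \]
By Fubini's theorem, $h^-\leq h\leq h^+$ a.e.\ on $I$ and $\int_I(h^+-h^-)<|E|/2$.
If $h=1$ a.e.\ on $E$, it follows that $h^-(t_0)>1/2$ for some $t_0\in E$.
By the choice of $\delta$, we have $|h^-(t)-h^-(t_0)|<1/2$ when $|t-t_0|\leq\delta$.
Thus $h\geq h^->0$ a.e.\ on $I\cap[t_0-\delta,t_0+\delta]$.
\end{proof}

\subsection{Quasi-continuity}
We need a regularity property which passes from lines to products.
The following is an almost everywhere version of a notion of Kempisty \cite{Kem}, and Lemma~\ref{lem:product} is modelled on his theorem on separately quasi-continuous functions.

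\begin{definition}
A measurable map $\psi$ from a manifold $\Omega$ to $X$ is \emph{essentially quasi-continuous} if the following holds for all open sets $O\subset\Omega$ and $U\subset X$.
If $O\cap\psi^{-1}(U)$ is non-null, then it contains a non-empty open set, up to a null set.
\end{definition}

This property is preserved by diffeomorphisms of $\Omega$, and it is trivially satisfied when $\Omega$ is a point.

\begin{lemma}\label{lem:product}
Let $\psi:\Omega\times\R\to X$ be measurable, and let $\Sc\subset\Map(\R,X)$ be homogeneous.
Suppose that
\begin{enumerate}
\item $\psi(\cdot,t)$ is essentially quasi-continuous for a.e.\ $t\in\R$,
\item $\psi(\omega,\cdot)\in\Sc$ for a.e.\ $\omega\in\Omega$.
\end{enumerate}
Then $\psi$ is essentially quasi-continuous.
\end{lemma}
\begin{proof}
We first record a consequence of (1).

\smallskip\noindent
$(*)$ Let $O'\subset\Omega$, $I'\subset\R$ and $U'\subset X$ be open, with $(O'\times I')\cap\psi^{-1}(U')$ non-null.
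Then there are a non-empty open set $O''\subset O'$ and a non-null set $E'\subset I'$ such that $\psi\in U'$ a.e.\ on $O''\times E'$.

\smallskip
Indeed, for a non-null set of $t\in I'$ there is a non-empty basic open set $O''\subset O'$ on which $\psi(\cdot,t)\in U'$ a.e.
The basis is countable, so a single $O''$ serves for a non-null set of $t$.

Now let $O\subset\Omega\times\R$ and $U\subset X$ be open, with $O\cap\psi^{-1}(U)$ non-null.
Suppose, for a contradiction, that every non-empty open subset of $O$ meets $\psi^{-1}(X\setminus U)$ in a non-null set.
Choose an open set $U_0$ with $\overline{U_0}\subset U$ and an open box in $O$, whose second side is a bounded interval $I$, such that the box meets $\psi^{-1}(U_0)$ in a non-null set.
Choose a continuous $f:X\to[0,1]$ which equals $1$ on $U_0$ and vanishes on an open set $U_1\supset X\setminus U$.

By $(*)$, there are a non-empty open set $O_0$ with $O_0\times I\subset O$ and a non-null set $E\subset I$ such that $f\circ\psi=1$ a.e.\ on $O_0\times E$.
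Let $\delta$ be given by Lemma~\ref{lem:interval}, and subdivide $I$ into open intervals $I_1,\dots,I_k$ of length less than $\delta/2$.
Apply $(*)$ to $U_1$ and $O_{i-1}\times I_i$, successively for $i=1,\dots,k$.
This gives non-empty open sets $O_0\supset O_1\supset\dots\supset O_k$ and non-null sets $E_i\subset I_i$ such that $f\circ\psi=0$ a.e.\ on $O_i\times E_i$.

For a.e.\ $\omega\in O_k$, the map $\xi=\psi(\omega,\cdot)$ belongs to $\Sc$, and $f\circ\xi$ equals $1$ a.e.\ on $E$ and vanishes a.e.\ on every $E_i$.
Each subinterval of $I$ of length $\delta$ contains some $I_i$, so this contradicts the choice of $\delta$.
\end{proof}

\section{Ergodicity And Mixing}

Let $A=\exp\mathfrak{a}$ be a maximal connected split subgroup of $P$, let $\Delta$ be the set of simple roots, and let $W$ be the Weyl group, generated by the reflections $s_\alpha$ for $\alpha\in\Delta$.
Let $V$ be the connected subgroup whose Lie algebra is the sum of the negative root spaces.
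The map $v\mapsto vP$ is a diffeomorphism of $V$ onto an open conull subset of $G/P$.
The subgroups of $G$ containing $P$ are the groups $Q_\Theta=PW_\Theta P$ for $\Theta\subset\Delta$, where $W_\Theta=\langle s_\alpha:\alpha\in\Theta\rangle$.
We write $Q_\alpha$ for $Q_{\{\alpha\}}$, and call two points of $G/P$ \emph{$\alpha$-adjacent} if they have the same image in $G/Q_\alpha$.

We use two classical facts.

\begin{theorem}[{\cite[\S2.2 and \S4.3]{Zim}}]\label{thm:classical}
\begin{enumerate}
\item For every $a\in A\setminus\{e\}$, right translation by $a$ is mixing, and in particular ergodic, on $\Gamma\backslash G$.
\item For every $\Gamma$-space $X$ there exists a measurable $\Gamma$-map $G/P\to\Prob(X)$.
\end{enumerate}
\end{theorem}

The following argument is taken from the proof of Margulis' superrigidity theorem, see \cite[Ch.~VII]{Mar} and \cite[Ch.~5]{Zim}.
Maps defined on $G/A$ or on $G/P$ are also regarded as maps on $G$.

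\begin{lemma}\label{lem:margulis}
Let $X$ be a $\Gamma$-space and $\Phi:G/A\to X$ a measurable $\Gamma$-map.
Let $L<G$ be a closed one-parameter subgroup which is centralized by some $a\in A\setminus\{e\}$, and put $\Phi_g(l)=\Phi(gl)$.
Then there is a translation invariant set $\Sc\subset\Map(L,X)$ such that
\[ \Phi_g\in\Sc\subset\overline{\Gamma\Phi_g}\qquad\text{for a.e.\ } g\in G. \]
In particular, $\Sc$ is homogeneous.
\end{lemma}
\begin{proof}
Let $\Sc$ be the essential image of the measurable map $g\mapsto\Phi_g$.
It contains a.e.\ $\Phi_g$, and it is translation invariant since $\Phi_{gl}=\Phi_g(l\,\cdot)$.
We have $\Phi_{\gamma ga}=\gamma\Phi_g$.
Hence, if $\mathcal{U}$ is an open set meeting $\Sc$, then $\{g:\Phi_g\in\Gamma\mathcal{U}\}$ is non-null, left $\Gamma$-invariant and right $a$-invariant.
By ergodicity it is conull.
Now let $\mathcal{U}$ run over a countable basis.
\end{proof}

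Our second use of the rank assumption is topological.
The next proposition is the mechanism behind Dani's theorem \cite{Dan}; we include a proof of the form that we need.

\begin{proposition}\label{prop:pairs}
The action of $\Gamma$ on $G/P$ is minimal.
Let $R\subset G/P\times G/P$ be closed and $\Gamma$-invariant, and suppose that some $(y,y')\in R$ has distinct images in $G/Q_\Theta$.
Then there exists $\alpha\in\Delta\setminus\Theta$ such that $R$ contains all the $\alpha$-adjacent pairs.
\end{proposition}
\begin{proof}
Let $a=\exp H$, where $H\neq0$ lies in the closed positive Weyl chamber.
The limit $\rho(v)=\lim_na^nva^{-n}$ exists locally uniformly on $V$.
By mixing, for all non-empty open sets $O,O'\subset G$, the set $Oa^nO'$ meets $\Gamma$ once $n$ is large.
So for all $g,h\in G$ there are elements $\gamma_k=g_ka^{n_k}h_k\in\Gamma$ with $g_k\to g$, $h_k\to h$ and $n_k\to\infty$.
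They satisfy
\begin{equation}\label{eq:limit}
\gamma_ky\to g\rho(v)P\qquad\text{whenever } hy=vP,\ v\in V.
\end{equation}
For regular $H$ we have $\rho\equiv e$, and minimality follows.

The $G$-orbit of $(y,y')$ contains $(P,wP)$ for some $w\notin W_\Theta$.
Let $w=s_{\alpha_1}\cdots s_{\alpha_r}$ be a reduced word.
One of its letters is $s_\alpha$ with $\alpha\notin\Theta$.
We have $PwP=Ps_{\alpha_1}P\cdots Ps_{\alpha_r}P$, and the closure of $Ps_{\alpha_i}P$ is $Q_{\alpha_i}\supset P$.
Thus the closure of $PwP$ contains $Q_\alpha$, and the closure of $G(y,y')$ contains all the $\alpha$-adjacent pairs.

Choose $H$ with $\alpha(H)=0$ and $\beta(H)>0$ for the other simple roots $\beta$.
It is non-zero, as the rank is at least two.
Then $\rho$ is a continuous retraction of $V$ onto $V\cap Q_\alpha$.
For $e\neq v_0\in V\cap Q_\alpha$, the pair $(P,v_0P)$ is $\alpha$-adjacent and $\rho(e)\neq\rho(v_0)$.
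Approximating this pair, we find $h\in G$ with $hy=vP$, $hy'=v'P$ and $\rho(v)\neq\rho(v')$.
By \eqref{eq:limit},
\[ (g\rho(v)P,\ g\rho(v')P)\in R\qquad\text{for every } g\in G. \]
Since $Q_\alpha=P\cup Ps_\alpha P$, the group $G$ is transitive on pairs of distinct $\alpha$-adjacent points.
These pairs accumulate on the whole diagonal, and $R$ is closed.
\end{proof}

\section{Proof of Theorems \ref{thm:boundary}, \ref{thm:map} and \ref{thm:median}}

Theorem~\ref{thm:map} occupies the first two subsections, and Theorem~\ref{thm:boundary} is derived from it in the third.
The last subsection proves Theorem~\ref{thm:median} directly from Lemmata \ref{lem:cube} and \ref{lem:margulis}.

\subsection{Proof of Theorem \ref{thm:map}: Regularity of boundary maps}
We will need the main step for maps defined on $G/A$.

\begin{proposition}\label{prop:regular}
Let $X$ be a tame $\Gamma$-space and $\Phi:G/A\to X$ a measurable $\Gamma$-map.
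For a.e.\ $g\in G$, the map $v\mapsto\Phi(gv)$ is essentially quasi-continuous on $V$.
\end{proposition}
\begin{proof}
Choose a basis $Y_1,\dots,Y_d$ of the Lie algebra of $V$ which consists of root vectors, listed so that the absolute values of the heights do not increase.
The span of $Y_1,\dots,Y_j$ is an ideal, and we denote the corresponding normal subgroup of $V$ by $V_j$.
We show by induction on $j$ that $v\mapsto\Phi(gv)$ is essentially quasi-continuous on $V_j$ for a.e.\ $g$.
For $j=0$ there is nothing to prove.

Assume the claim for some $j<d$, and put $Y=Y_{j+1}$.
The kernel of the root of $Y$ is a non-zero subspace of $\mathfrak{a}$, because the rank is at least two.
So Lemma~\ref{lem:margulis} applies to $L=\exp(\R Y)$, and gives a homogeneous set $\Sc\subset\Map(\R,X)$.
The map $(v,t)\mapsto ve^{tY}$ is a diffeomorphism $V_j\times\R\to V_{j+1}$.
For $g\in G$, consider
\[ \psi(v,t)=\Phi(gve^{tY})=\Phi\big(ge^{tY}\cdot e^{-tY}ve^{tY}\big). \]
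By Fubini's theorem, a.e.\ $g$ has the following two properties.
First, the claim for $V_j$ holds at $ge^{tY}$ for a.e.\ $t$.
As conjugation by $e^{tY}$ is a diffeomorphism of $V_j$, the map $\psi(\cdot,t)$ is then essentially quasi-continuous.
Second, $\psi(v,\cdot)=\Phi_{gv}\in\Sc$ for a.e.\ $v$.
Lemma~\ref{lem:product} now gives the claim for $V_{j+1}$.
\end{proof}

Let $X$ and $\varphi$ be as in the theorem.
Since $gVP/P$ is open and conull, the proposition shows that $\varphi$ is essentially quasi-continuous on $G/P$.
Let $Z\subset G/P\times X$ be the essential image of $y\mapsto(y,\varphi(y))$.
It is closed and $\Gamma$-invariant, and its projections are $G/P$ and $X_\varphi$.
We write $p:Z\to G/P$ for the first projection, and $Z_y\subset X$ for its fiber over $y$.

We claim that $p$ is almost one-to-one.
Every non-empty open subset of $Z$ contains a set $Z\cap(O\times\overline U)$, where $O$ and $U$ are open and $O\times U$ meets $Z$.
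Then $O\cap\varphi^{-1}(U)$ is non-null, so $\varphi\in U$ a.e.\ on some non-empty open set $O'\subset O$.
The open set $O'\times(X\setminus\overline U)$ therefore misses $Z$.
That is, $p^{-1}(O')\subset O\times\overline U$, which proves the claim.

By Lemma~\ref{lem:almost} and Proposition~\ref{prop:pairs}, $Z$ is minimal, and so is its image $X_\varphi$.

\subsection{Proof of Theorem \ref{thm:map}: The parabolic subgroup}
Consider the closed $\Gamma$-invariant set
\[ R=\{(y,y')\in G/P\times G/P\ :\ Z_y\cap Z_{y'}\neq\varnothing\}. \]
Let $\Theta$ be the set of $\alpha\in\Delta$ for which $R$ contains all the $\alpha$-adjacent pairs, and put $Q=Q_\Theta$.
By Proposition~\ref{prop:pairs}, the two points of any pair in $R$ have the same image in $G/Q$.
Hence the composition $Z\to G/P\to G/Q$ factors through the quotient map $Z\to X_\varphi$.
We get a continuous surjective $\Gamma$-map
\[ \pi:X_\varphi\to G/Q,\qquad \pi(\varphi(gP))=gQ\ \text{ for a.e.\ } g. \]

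Let us show that $\pi$ is almost one-to-one.
For a closed set $C\subset X_\varphi$, let $O_C$ be the interior of $\{y:Z_y\subset C\}$.
Fix $\alpha\in\Theta$, and let $O'$ be the open set of points which are $\alpha$-adjacent to a point of $O_C$.
If $y'\in O'$ and $Z_{y'}$ is a single point, then $Z_{y'}\subset C$, by the definition of $\Theta$.
The one-point fibers are dense in $p^{-1}(O')$ by Lemma~\ref{lem:almost}, so $Z_{y'}\subset C$ for every $y'\in O'$.
Thus $O'=O_C$.
It follows that the preimage of $O_C$ in $G$ is right invariant under $P$ and under $Q_\alpha$ for $\alpha\in\Theta$, hence under $Q$.
So $O_C$ is the preimage of an open set $O\subset G/Q$, and $\pi^{-1}(O)\subset C$.
If $C$ has non-empty interior in $X_\varphi$, then $O\neq\varnothing$, since $p$ is almost one-to-one.
Every non-empty open subset of $X_\varphi$ contains such a set $C$, as required.

It remains to see that $\varphi$ factors through $G/Q$.
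Fix $\alpha\in\Theta$ and a representative $s\in Q$ of $s_\alpha$ which normalizes $A$.
The formula
\[ \Phi(g)=\big(\varphi(gP),\varphi(gsP)\big) \]
defines a measurable $\Gamma$-map from $G/A$ to the tame space $X_\varphi\times X_\varphi$.
For a.e.\ $g$, the map $v\mapsto\Phi(gv)$ is essentially quasi-continuous by Proposition~\ref{prop:regular}, and both coordinates of $\Phi(gv)$ lie in $\pi^{-1}(gvQ)$ for a.e.\ $v$.
Fix such a $g$ and $\epsilon>0$.
The map $v\mapsto gvQ$ is continuous and open.
So, by Lemma~\ref{lem:almost}, the fiber $\pi^{-1}(gvQ)$ has diameter less than $\epsilon$ for all $v$ in a dense open set.
The set of $v$ for which the two coordinates are more than $\epsilon$ apart therefore contains no non-empty open set, even up to a null set.
By essential quasi-continuity it is null.

We conclude that $\varphi(gsP)=\varphi(gP)$ for a.e.\ $g$.
The elements of $G$ whose right translations preserve $\varphi$ a.e.\ form a subgroup.
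It contains $P$ and the elements $s$ above, hence it contains $Q$.
So $\varphi$ descends to a measurable map $G/Q\to X_\varphi$, which is a section of $\pi$.
Finally, after a change on a null set it is a section at every point, and a section of $\pi$ is continuous wherever the fiber is a single point.
These points form a dense $G_\delta$ set. \qed

\subsection{Proof of Theorem \ref{thm:boundary}}
Let $\var{}\phi:G/P\to\Prob(X)$ be a measurable $\Gamma$-map; one exists by Theorem~\ref{thm:classical}.
The space $\Prob(X)$ is tame, so the essential image of $\phi$ is minimal by Theorem~\ref{thm:map}.
As $X$ is a boundary, this image contains a Dirac mass, and hence it equals the set of Dirac masses, which we identify with $X$.
Theorem~\ref{thm:map} now provides $Q$, the map $\pi$ and the section.

If $\phi'$ is a second such map, then it also takes values in $X$, and the essential image of $(\phi,\phi')$ in $X\times X$ is minimal.
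It meets the diagonal, because $X$ is proximal.
So it lies in the diagonal, and $\phi=\phi'$. \qed

\subsection{Proof of Theorem \ref{thm:median}}
The main point is the following lemma.

\begin{lemma}\label{lem:constant}
Let $M$ be as in Theorem~\ref{thm:median}, and let $\psi:G/P\to\Prob(M)$ be a measurable $\Gamma$-map.
For every closed half-space $\hs$, the function $y\mapsto\psi(y)(\hs)$ is essentially constant.
\end{lemma}
\begin{proof}
Fix $\alpha\in\Delta$ and a non-zero vector $Y$ in the root space of $-\alpha$.
With $\theta$ a Cartan involution which is $-1$ on $\mathfrak a$, the group $T=\exp\R(Y+\theta Y)$ is a circle.
It lies in $Q_\alpha$ but not in $P$, and it is centralized by $\exp(\ker\alpha)$.
We show that $g\mapsto\psi(gP)(\hs)$ is a.e.\ invariant under right translations by $T$.
This is enough, since $P$ and these circles generate $G$.

We write $T=\R/\Z$.
Suppose that the invariance fails.
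By Lemma~\ref{lem:margulis}, there is $\xi\in\Map(T,\Prob(M))$ whose translates all lie in $\overline{\Gamma\xi}$ and for which $t\mapsto\xi(t)(\hs)$ is not essentially constant.
Choose $c\in(0,1)$ such that $\xi(t)(\hs)\neq c$ a.e.\ and such that
\[ E=\{t:\xi(t)(\hs)>c\} \]
is neither null nor conull.
Fix an integer $k>\max\{1/c,1/(1-c)\}$, and put $\kappa=\min\{|E|,1-|E|\}/2k$.

Let $E_s=E-s$ and $d(s)=|E\setminus E_s|=|E_s\setminus E|$.
The function $d$ is continuous, and its zeros form a proper closed subgroup of $T$, which is finite.
So we can choose distinct non-zero elements $s_i\to0$ with $0<d(s_i)<\kappa$ and $d(s_i-s_j)>0$ for $i\neq j$.
For each $i$ we have $\inf_{j\neq i}d(s_i-s_j)>0$, and we fix $0<\eta_i<\kappa$ smaller than half of this infimum.

We claim that there are disjoint closed convex sets $A_i,B_i$ such that, outside a set of $t$ of measure less than $\eta_i$,
\begin{equation}\label{eq:walls}
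\xi(t)(A_i)>c\ \text{ if } t\in E_{s_i},\qquad \xi(t)(B_i)>1-c\ \text{ if } t\notin E_{s_i}.
\end{equation}
By Lemma~\ref{lem:nbhd}, there is a closed convex set $D\subset\hs^*$ with $\xi(t)(D)>1-c$ for all $t\notin E$ outside a set of measure less than $\eta_i/2$.
Take disjoint closed convex neighborhoods $A'$ of $\hs$ and $B'$ of $D$.
Giving mass more than $c$ to the interior of $A'$ is an open condition on a probability measure, and so is giving mass more than $1-c$ to the interior of $B'$.
Hence, if $\gamma\xi$ is close enough to $\xi(\cdot+s_i)$ in measure, the sets $A_i=\gamma^{-1}A'$ and $B_i=\gamma^{-1}B'$ have the claimed property.

For $i\neq j$, the set $E_{s_i}\setminus E_{s_j}$ has measure greater than $\eta_i+\eta_j$.
So \eqref{eq:walls} gives a point $t$ with $\xi(t)(A_i)+\xi(t)(B_j)>1$, and thus $A_i\cap B_j\neq\varnothing$.
Next, take any $k$ indices.
By the choice of $\kappa$, there is $t\in E$ with $\xi(t)(A_i)>c$ for all of them.
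As $kc>1$, two of these sets $A_i$ intersect.
In the same way, using $T\setminus E$, two of the corresponding sets $B_i$ intersect.
By Ramsey's theorem, we can pass to an infinite set of indices on which the $A_i$ pairwise intersect, and so do the $B_i$.
Lemma~\ref{lem:cube} then yields an infinite cube, a contradiction.
\end{proof}

Countably many closed half-spaces separate the points of $M$, by Lemma~\ref{lem:median}(4) and second countability.
So the lemma, applied to Dirac masses, shows that every measurable $\Gamma$-map $G/P\to M$ is constant.

To find an invariant cube, we pass to a minimal non-empty closed invariant subalgebra, and call it $M$ again.
Take $\psi$ from Theorem~\ref{thm:classical}, and let $\nu$ be its average with respect to a probability measure in the Lebesgue class.
By Lemma~\ref{lem:constant}, $\nu(\gamma\hs)=\nu(\hs)$ for every $\gamma\in\Gamma$ and every closed half-space $\hs$.
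The closed half-spaces with $\nu(\hs)>1/2$ pairwise intersect.
Their intersection is thus a non-empty closed invariant convex set, so it is $M$.
In other words, $\nu(\hs)\leq1/2$ for every closed half-space $\hs\neq M$.

Let $\hs$ be a non-empty closed half-space.
By Lemmata \ref{lem:nbhd} and \ref{lem:median}(4), every compact subset of $\hs^*$ lies in a closed half-space disjoint from $\hs$.
Hence $\nu(\hs^*)\leq1/2$, that is, $\nu(\hs)\geq1/2$.

Finally, fix $x$ in the support of $\nu$.
Any two non-empty closed half-spaces which miss $x$ intersect, for otherwise their union would be a closed set of full measure missing $x$.
So all of them have a common point $x^*$.
A non-empty closed half-space must then meet $[x,x^*]$, and Lemma~\ref{lem:median}(4) gives $[x,x^*]=M$.
Therefore $\Ends(M)$ is non-empty.
It is $\Gamma$-invariant, it is a cube by Lemma~\ref{lem:median}(5), and it is finite because $M$ has no infinite cube. \qed

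\end{document}
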